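\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}[1]{\mathbf 1[#1]}
\newcommand{\Rb}{\bar R}
\newcommand{\eps}{\varepsilon}

\title[Erasure capacity at every rate]
{Doubly Transitive Codes Achieve Erasure Capacity at Every Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random erasures in symmetric linear codes, and more generally in
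matroids, allowing the rate $R=k/n$ to approach $0$ or $1$ arbitrarily fast.
We prove that doubly transitive $[n,k]$ codes, over any fields, achieve
capacity under symbol decoding if and only if $\min(k,n-k)\to\infty$.
Earlier arguments from symmetry give nothing once $R$ or $1-R$ is
polynomially small. For transitive codes it suffices that
$R(1-R)\Delta\to\infty$, where $\Delta$ is the size of the smallest orbit of
a point stabilizer on the other coordinates, and we also give a necessary and
sufficient condition. The main tool is an influence inequality for spanning
in a matroid that does not lose the usual factor $\log(1/p)$. As an
application, extended binary BCH codes achieve capacity under block decoding
whenever their dimension and redundancy both grow.
\end{abstract}

\maketitle

\section{Introduction and outline}\label{Sintro}

Take the projective plane of order $2^s$ and the binary code spanned by its
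lines. It has length $n=4^s+2^s+1$ and dimension $k=3^s+1$. A codeword is
stored, and each of its bits survives independently with probability $p$.
Fewer than $k$ bits cannot determine the codeword. Do $1.01k$ random bits
determine nearly all the others? And can the dual code, which has $k$
independent parity checks, fill in nearly all of $0.99k$ random erasures?
Codes that do this, with $0.01$ replaced by any positive constant, are said to
achieve capacity on the erasure channel.

The automorphism group of this code is doubly transitive. Kudekar, Kumar,
Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KKMPSU} proved that
doubly transitive codes of constant rate $R=k/n$ achieve capacity: the chance
of recovering a symbol rises from near $0$ to near $1$ as $p$ crosses a window
of width $O(1/\log n)$ around $R$. For small $R$ the window has to be short
compared with $R$, and they note that their argument extends as far as
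$R\log n\to\infty$. Kumar, Calderbank and Pfister \cite{KCP} obtained the
width $O(1/\log\Delta)$ for transitive codes, where $\Delta$ is the size of
the smallest orbit of a point stabilizer on the other coordinates. Using the
biased form of Talagrand's inequality \cite{Tal94} in these arguments gives
the width $O(R\log(2/R)/\log\Delta)$, which reaches rates $n^{-o(1)}$.

In our example $R$ is roughly $n^{-0.21}$, and none of these bounds gives a
sharp threshold. The obstacle is real for general monotone events. Containing
a triangle is a highly symmetric property of a random graph, yet its window is
as wide as its threshold. Accordingly, the results known to us at polynomially
small rates use the structure of particular codes. Abbe, Shpilka and Wigderson
\cite{ASW} treated Reed--Muller codes of very low and very high degree.
Sberlo and Shpilka \cite{SS} and Bhandari, Harsha, Saptharishi and Srinivasan
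\cite{BHSS} extended this to degree, respectively codegree, at most a small
constant fraction of the number of variables. Whether symmetry alone suffices
at such rates was left open.

We show that it does. By Theorem~\ref{Tdouble}, doubly transitive codes
achieve capacity under the obviously necessary condition that $k$ and $n-k$
both tend to infinity. For transitive codes with $R\le1/2$,
Theorem~\ref{Twindow} gives a window of width $O(R/\log(R\Delta))$. Both
follow from Theorem~\ref{Tinf}, an inequality of Kahn--Kalai--Linial type
\cite{KKL} for the event that a random set spans a given element of a matroid.

The idea is as follows. By Bourgain's theorem \cite{Fri}, a coarse threshold
comes with a small set $A$ whose addition to the random set noticeably raises
the chance of the event. For triangles this leads to no contradiction, since
$A$ is too unlikely to be sampled. For spanning, however, $A$ need not be
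sampled. It is enough that $A$ be \emph{spanned}, and inside the window this
has probability bounded away from $0$, however small $p$ is. So the target
element must be correlated with an element of $A$. The exchange property shows
that few elements can be correlated with the target, and symmetry shows that
a few elements have little influence. To make this quantitative we use the
global hypercontractivity of Keevash, Lifshitz, Long and Minzer \cite{KLLM}.

\subsubsection*{Outline}
Section~\ref{Sdef} introduces spanning thresholds and influences, and
Section~\ref{Smain} states the results. The two estimates special to matroids
are proved in Section~\ref{Sboost}. They are combined in Section~\ref{Sinf} to
give the influence inequality, which is integrated in Section~\ref{Sconc}.
Section~\ref{SBCH} treats block decoding of BCH codes. Section~\ref{Sex} gives
examples, among them one showing that our condition on $R\Delta$ cannot be
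weakened.

\section{Thresholds, erasures, and influences}\label{Sdef}

Throughout, $M$ is a matroid of rank $k$ on a set $E$ of $n$ elements, with
$0<k<n$ and closure operator $\cl$; see \cite{Oxley}. We write
\[
 R:=k/n,\qquad \Rb:=\min(R,1-R).
\]
We always assume that $M$ is \emph{transitive}, meaning that its automorphism
group is transitive on $E$. Then $M$ has no loops or coloops. Fix $e\in E$,
and let $\Delta$ be the size of the smallest orbit of the stabilizer of $e$ on
$E\setminus e$. Thus $\Delta=n-1$ if $M$ is doubly transitive. We write $j$
for $\{j\}$, logarithms are natural, and $c$ and $C$ are positive absolute
constants.

A linear code over any field gives the matroid of the columns of a generator
matrix. The symbol in position $e$ is determined by the symbols in a set $S$
exactly when $e\in\cl(S)$. Automorphisms of the code are automorphisms of the
matroid, and the dual code gives the dual matroid.

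Let $U_j$, $j\in E$, be independent and uniform on $(0,1)$, and let
$S=S_p:=\{j:U_j\le p\}$ be the set of surviving positions. Put $q:=1-p$. The
\emph{spanning threshold} of $e$ is
\[
 T=T_e:=\min\{p: e\in\cl(S_p\setminus e)\}.
\]
Its distribution does not depend on $e$. Define
\begin{equation}\label{xz}
 x=x(p):=\Pr(T\le p),\qquad z=z(p):=\Pr(e\in\cl(S))=1-q(1-x).
\end{equation}
So $x$ is the probability that a symbol can be recovered, given that it is
erased. It is a polynomial increasing strictly from $x(0)=0$ to $x(1)=1$, and
$z\ge x$. Let $\mu$ be the median, $x(\mu)=1/2$.

A sequence of codes or matroids \emph{achieves capacity} if
\begin{equation}\label{cap}
 x(R+\delta\Rb)\to1\qquad\text{for every fixed } 0<\delta<1 .
\end{equation}
At low rate this asks for recovery from about $(1+\delta)k$ surviving symbols,
and at high rate from about $(1-\delta)(n-k)$ erasures. These are the
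normalizations of \cite{ASW}.

If the $U_j$ are read as costs, the greedy algorithm puts $e$ in the
minimum-cost basis exactly when $U_e<T_e$, and $T_e$ is independent of $U_e$.
(It is the Vickrey--Clarke--Groves threshold of $e$.) Let $c^*$ be the cost of
this basis. Conditioning on all costs but one, as in
\cite[Section~4]{JS}, gives
\begin{equation}\label{area}
 k=n\,\E T,\qquad \E c^*=\tfrac n2\,\E T^2 .
\end{equation}
The first identity, $\E T=R$, is the area theorem of coding theory \cite{AKB}.

For $X\subseteq E\setminus e$, the element $e$ is spanned by $X$ in the dual
matroid exactly when it is not spanned by $E\setminus(X\cup e)$ in $M$. So the
threshold of the dual, for the costs $1-U_j$, is $1-T$. Duality preserves
$\Rb$ and $\Delta$, and will let us assume $R\le1/2$.

\begin{lemma}\label{Lbasic}
We have $R/2\le\mu\le2R$, and $\Pr(T>i\mu)\le2^{-i}$ for integers $i\ge0$.
Moreover $\Var T\le C\Rb^2$, and a sequence achieves capacity if and only if
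$\E|T-R|=o(\Rb)$.
\end{lemma}

\begin{proof}
A union of $i$ independent copies of $S_\mu$ is distributed as $S_p$ for some
$p\le i\mu$, and spans $e$ if any copy does. This gives the tail bound, and
hence $R=\E T\le2\mu$. Markov's inequality gives $\mu\le2R$. Therefore
$\E T^2\le CR^2$, and $\Var T\le C\Rb^2$ by duality.

Let $Y:=(T-R)/\Rb$, so that \eqref{cap} says $\Pr(Y>\delta)\to0$. This
follows from $\E|Y|\to0$. Conversely, since $\E Y=0$,
\[
 \tfrac12\E|Y|=\E\max(Y,0)\le\delta+\bigl(\E Y^2\,\Pr(Y>\delta)\bigr)^{1/2},
\]
and $\E Y^2\le C$.
\end{proof}

We also need the standard Fourier expansion on the $p$-biased cube; see
\cite[Chapter~8]{OD}. Fix $0<p<1$, and let $\sigma:=\sqrt{pq}$ and
$\chi_j:=(\one{j\in S}-p)/\sigma$. The products $\chi_A:=\prod_{j\in A}\chi_j$
are an orthonormal basis, and we write $g=\sum_A\hat g(A)\chi_A$ for
$g\colon2^E\to\mathbb R$. Let $\partial_jg(S):=g(S\cup j)-g(S\setminus j)$ and
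$\partial_A:=\prod_{j\in A}\partial_j$. Then
\begin{equation}\label{deriv}
 \sigma^{|A|}\partial_Ag=\sum_{B\supseteq A}\hat g(B)\chi_{B\setminus A},
 \qquad \frac{d}{dp}\E g=\sum_j\E\,\partial_jg .
\end{equation}
The noise operator is $N_\theta g:=\sum_A\theta^{|A|}\hat g(A)\chi_A$.

Our interest is in the increasing function
$f(S):=\one{e\in\cl(S\setminus e)}$, which has mean $x$. The \emph{influence}
of $j$ is $I_j:=\E\,\partial_jf$. Since $\partial_jf$ is $0$ or $1$,
\eqref{deriv} gives
\begin{equation}\label{infl}
 pq\,I_j=\sum_{A\ni j}\hat f(A)^2,\qquad x'=\sum_jI_j .
\end{equation}
Three quantities will recur:
\begin{equation}\label{VKW}
 V:=x(1-x),\qquad K:=\frac{pq\,x'}{V},\qquad W:=pq\sum_jI_j^2 .
\end{equation}
The numbers $\hat f(A)^2/V$, $A\ne\emptyset$, sum to $1$, and by \eqref{infl}
the mean of $|A|$ under these weights is $K$. In particular $K\ge1$. Also
$W=\sum_j\hat f(j)^2$, so $0<W\le V$.

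\section{Main results}\label{Smain}

We first answer the question raised in the introduction. The field may vary
along the sequence, and indeed the matroids need not be representable.

\begin{theorem}\label{Tdouble}
A sequence of doubly transitive linear codes, or of doubly transitive
matroids, achieves capacity if and only if $\min(k,n-k)\to\infty$.
\end{theorem}

The sufficiency is the case $\Delta=n-1$ of the following estimate.

\begin{theorem}\label{Twindow}
Let $M$ be a transitive matroid with $D:=\Rb\Delta\ge2$. Then
\begin{equation}\label{var}
 \Var T\le\frac{C\Rb^2}{\log^2D}.
\end{equation}
If $R\le1/2$ and $0<\delta\le1$, then
\begin{align}
 \Pr(T\ge R+\delta\Rb)&\le CD^{-c\delta},\label{upper}\\
 \Pr(T\le R-\delta\Rb)&\le C\exp\bigl(-c\sqrt{\delta\log D}\bigr).\label{lower}
\end{align}
If $R\ge1/2$, the same holds with the two right-hand sides interchanged.
In particular, a sequence with $D\to\infty$ achieves capacity.
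\end{theorem}

At constant rate this recovers the widths in \cite{KKMPSU,KCP}. No finite
lower bound on $D$ is enough for capacity; see Example~\ref{Eblocks}.

Behind Theorem~\ref{Twindow} is an inequality valid at each $p$. It says that
a slowly rising recovery probability must be visible in the influences of
single elements.

\begin{theorem}\label{Tinf}
For a transitive matroid and $0<p<1$,
\begin{equation}\label{main}
 W\ge\theta^{70K}V^2,\qquad\text{where }\theta:=zq^2/8 .
\end{equation}
Consequently
\begin{equation}\label{ode}
 p\,x'\ge\frac{V\log(V^2/W)}{350\log(2/z)}
 \qquad\text{and}\qquad
 p\,x'\ge\frac{V\log(p\Delta)}{360\log(2/z)} .
\end{equation}
\end{theorem}

The point is the denominator. The inequality for general monotone events
\cite{Tal94} has $\log(2/p)$ there. Ours has $\log(2/z)$, which is bounded
inside the window no matter how small $p$ is. The first bound in \eqref{ode}
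makes no reference to orbits, and it leads to an exact criterion.

\begin{theorem}\label{Tcrit}
A sequence of transitive matroids achieves capacity if and only if
$\int_0^1W(p)\,dp=o(\Rb)$.
\end{theorem}

These results concern the recovery of one symbol. Recovering the whole
codeword requires some information on the minimum distance, which is available
for BCH codes. The following was proved for constant rate in \cite{KKMPSU}.

\begin{theorem}\label{TBCH}
Consider any sequence of extended binary primitive narrow-sense BCH codes with
$\min(k,n-k)\to\infty$, and fix $0<\delta<1$. If each bit survives with
probability $R+\delta\Rb$, then the entire codeword is determined with
probability tending to $1$.
\end{theorem}

Finally, \eqref{var} has a direct meaning for random optimization.

\begin{corollary}\label{Ccost}
For a transitive matroid with $D\ge2$ and independent uniform costs on
$(0,1)$,
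\[
 \frac{k^2}{2n}\le\E c^*\le\frac{k^2}{2n}\Bigl(1+\frac C{\log^2D}\Bigr).
\]
\end{corollary}

\begin{proof}
By \eqref{area}, $\E c^*=\frac n2(R^2+\Var T)$. Apply \eqref{var}.
\end{proof}

\section{Boosters and covariances}\label{Sboost}

Fix $0<p<1$, and let $Z_j:=\one{j\in\cl(S)}$. These are increasing functions
of $S$, all with mean $z$. We use Harris's inequality \cite{Harris}, which
says that increasing functions of $S$ have nonnegative covariance.

The first lemma bounds the effect of adding a set $A$ by covariances of pairs.

\begin{lemma}\label{Lboost}
For every nonempty $A\subseteq E\setminus e$,
\begin{equation}\label{boost}
 \Pr\bigl(e\in\cl(S\cup A)\setminus\cl(S)\bigr)
 \le z^{-|A|}\sum_{a\in A}\Cov(Z_e,Z_a).
\end{equation}
If $\Cov(Z_e,Z_a)\le\kappa$ for all $a\in A$, then, with $\theta$ as in
\eqref{main},
\begin{equation}\label{global}
 \E(\partial_Af)^2\le\kappa\,\theta^{-|A|}.
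\end{equation}
\end{lemma}

\begin{proof}
Let $G:=\one{e\in\cl(S\cup A)}$ and $Z_A:=\prod_{a\in A}Z_a$. When $Z_A=1$ we
have $\cl(S\cup A)=\cl(S)$, so $GZ_A=Z_eZ_A$. By Harris's inequality,
\[
 \E G\,\E Z_A\le\E(GZ_A)=\E(Z_eZ_A)=z\,\E Z_A+\Cov(Z_e,Z_A),
\]
and also $\E Z_A\ge z^{|A|}$. Next, as in Newman's covariance inequalities
\cite{Newman}, observe that $\sum_{a\in A}Z_a-Z_A$ is an increasing function
of the $Z_a$, and hence of $S$. Thus
$\Cov(Z_e,Z_A)\le\sum_{a\in A}\Cov(Z_e,Z_a)$. The left side of \eqref{boost}
is $\E G-z$, and \eqref{boost} follows.

Write $\ell:=|A|$. Since $f$ is increasing, $\partial_Af$ vanishes outside the
event $\mathcal E:=\{f(S\cup A)\ne f(S\setminus A)\}$, and always
$|\partial_Af|\le2^\ell$. The event $\mathcal E$ is independent of
$S\cap(A\cup e)$. If it occurs and $S\cap(A\cup e)=\emptyset$, then
$e\in\cl(S\cup A)\setminus\cl(S)$. Hence
$q^{\ell+1}\Pr(\mathcal E)\le\ell\kappa z^{-\ell}$, and
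\[
 \E(\partial_Af)^2\le4^\ell\,\ell\,\kappa\,z^{-\ell}q^{-\ell-1}
 \le\kappa\bigl(8/(zq^2)\bigr)^{\ell}. \qedhere
\]
\end{proof}

We next show that few elements are correlated with $e$. The ordinary
Poincar\'e inequality is inconvenient for this, because one new element can
occasionally enlarge the closure enormously. We use an $L^1$ version, a
variant of inequalities of Talagrand \cite{Tal93} and Bobkov and G\"otze
\cite{BG}, proved by the tensorization method of the latter. Let
$\nabla_jF(S):=F(S\cup j)-F(S)$, which is $0$ when $j\in S$, and let
$|\nabla F|^2:=\sum_j(\nabla_jF)^2$.

\begin{lemma}\label{LP}
For every $F\colon2^E\to[0,1]$, we have $\Var F\le\sqrt{2p}\;\E|\nabla F|$.
\end{lemma}

\begin{proof}
Let $\phi(u):=u(1-u)$. Since $\Var F=\phi(\E F)-\E\phi(F)$, it suffices to
prove
\begin{equation}\label{bob}
 \phi(\E F)\le\E\sqrt{\phi(F)^2+2p|\nabla F|^2}.
\end{equation}
Suppose first that $E=\{j\}$, and put $a=F(\emptyset)$, $b=F(j)$, $d=b-a$.
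Then
\[
 \phi(qa+pb)=q\bigl(\phi(a)+pd^2\bigr)+p\,\phi(b).
\]
As $2\phi(a)+pd^2\le2$, we have $(\phi(a)+pd^2)^2\le\phi(a)^2+2pd^2$, which
gives \eqref{bob}.

In general, use induction on $|E|$. Let $\E_j$ denote averaging over one
coordinate $j$, and $\nabla'$ the gradient in the remaining coordinates. These
commute. The induction hypothesis, applied to $\E_jF$, gives
\[
 \phi(\E F)\le\E\sqrt{\phi(\E_jF)^2+2p|\E_j\nabla'F|^2}.
\]
The one-coordinate case gives
$\phi(\E_jF)\le\E_j\sqrt{\phi(F)^2+2p(\nabla_jF)^2}$. Substitute this, and
move $\E_j$ outside the square root by convexity of the Euclidean norm. The
result is \eqref{bob}.
\end{proof}

\begin{lemma}\label{Lfew}
For $\kappa>0$, the set $B:=\{j\ne e:\Cov(Z_e,Z_j)>\kappa\}$ satisfies
$p|B|\le K^3\kappa^{-8}$.
\end{lemma}

\begin{proof}
Assume $B\ne\emptyset$, and let $F:=|B|^{-1}\sum_{j\in B}Z_j$. Then
$\kappa<\Cov(Z_e,F)\le\sqrt{\Var F}$. Put $\beta_j:=\nabla_jF\ge0$ and
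$\Sigma:=\sum_j\beta_j$.

The set $P_j:=\cl(S\cup j)\setminus\cl(S)$ has at least
$|P_j\cap B|=|B|\beta_j$ elements. By the exchange property, every $i\in P_j$
has $\cl(S\cup i)=\cl(S\cup j)$, and therefore $\beta_i=\beta_j$. So
$\Sigma\ge|B|\beta_j^2$ for each $j$, and
\[
 |\nabla F|^2\le\Sigma\,\max_j\beta_j\le\Sigma^{3/2}|B|^{-1/2}.
\]
Since $\E F=z$ for every $p$, \eqref{deriv} gives
$\E\Sigma=q\sum_j\E\,\partial_jF=qz'$. Lemma~\ref{LP} and Jensen's inequality
now yield
\[
 \Var F\le\sqrt{2p}\,|B|^{-1/4}(qz')^{3/4}
 =\sqrt2\,(pqz')^{3/4}(p|B|)^{-1/4}.
\]
By \eqref{xz}, $z'=1-x+qx'$, so $pqz'\le pq+KV\le(1+K)/4\le K/2$. Thus
$\kappa^2\le K^{3/4}(p|B|)^{-1/4}$, as required.
\end{proof}

\begin{remark}
Lemma~\ref{Lboost} holds for any transitive closure operator.
Lemma~\ref{Lfew} is the only step in the proof of Theorem~\ref{Tinf} that uses
the exchange property.
\end{remark}

\section{A proof of Theorem \ref{Tinf}}\label{Sinf}

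The next lemma is a form of the global hypercontractive inequality of
\cite{KLLM}. We repeat their replacement argument in order to obtain the
parameters that we need.

\begin{lemma}\label{Lhyper}
Let $0<\theta\le1/8$. If $\E(\partial_Ag)^2\le\gamma\theta^{-|A|}$ for all
$A\subseteq E$, including $A=\emptyset$, then
$\E(N_\theta g)^4\le\gamma\,\E g^2$.
\end{lemma}

\begin{proof}
Let $\eps_j$ be independent uniform signs. From $|\chi_j|\le1/\sigma$ we get
$|\E\chi_j^3|\le\sigma^{-1}$ and $\E\chi_j^4\le\sigma^{-2}$. For real $u$ and
$v$ we have
$4\theta^3|uv^3|\sigma^{-1}\le2\theta^2u^2v^2+2\theta^4\sigma^{-2}v^4$, and so
\begin{align*}
 \E(u+\theta v\chi_j)^4
 &\le u^4+8\theta^2u^2v^2+3\theta^4\sigma^{-2}v^4\\
 &\le\E(u+2\theta v\eps_j)^4+3\theta^4\sigma^{-2}v^4 .
\end{align*}
Applying this to each coordinate in turn gives
\[
 \E(N_\theta g)^4\le\sum_A(3\theta^4\sigma^{-2})^{|A|}\,
 \E\Bigl(\sum_{B\supseteq A}(2\theta)^{|B\setminus A|}\hat g(B)\,
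 \eps_{B\setminus A}\Bigr)^4,
\]
where $\eps_B:=\prod_{j\in B}\eps_j$. Bonami's inequality
\cite[Chapter~9]{OD} states that
$\E(\sum_Ba_B\eps_B)^4\le(\sum_B3^{|B|}a_B^2)^2$. Since $12\theta^2\le1/2$,
the expectation in the term indexed by $A$ is at most
\[
 \Bigl(\sum_{B\supseteq A}\hat g(B)^2\Bigr)
 \Bigl(\sum_{B\supseteq A}2^{-|B\setminus A|}\hat g(B)^2\Bigr).
\]
By \eqref{deriv}, the first factor is
$\sigma^{2|A|}\E(\partial_Ag)^2\le\gamma(\sigma^2/\theta)^{|A|}$. Summing over
$A$,
\[
 \E(N_\theta g)^4\le\gamma\sum_B\bigl(3\theta^3+\tfrac12\bigr)^{|B|}\hat g(B)^2
 \le\gamma\,\E g^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tinf}]
Let $\kappa:=\theta^{8K}$, let $B$ be the set in Lemma~\ref{Lfew}, and let
$E':=E\setminus(B\cup e)$. Note that $\hat f(A)=0$ if $e\in A$. We bound
separately the Fourier weight of the sets that meet $B$ and of those inside
$E'$.

By \eqref{infl}, the Cauchy--Schwarz inequality and Lemma~\ref{Lfew},
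\begin{equation}\label{near}
 \sum_{A\cap B\ne\emptyset}\hat f(A)^2\le pq\sum_{j\in B}I_j
 \le\sqrt{pq|B|\,W}\le K^{3/2}\kappa^{-4}\sqrt W .
\end{equation}

Let $g:=\sum_{A\subseteq E'}\hat f(A)\chi_A$, which is $f$ averaged over the
coordinates in $B$. For $j\in E'$, put $h_j:=\partial_jg$. Then
$0\le h_j\le1$ and $\E h_j=I_j$. For $A\subseteq E'\setminus j$, Jensen's
inequality and \eqref{global} give
\[
 \E(\partial_Ah_j)^2\le\E(\partial_{A\cup j}f)^2
 \le(\kappa/\theta)\,\theta^{-|A|},
\]
and $\partial_Ah_j=0$ for all other $A$. By H\"older's inequality and
Lemma~\ref{Lhyper},
\[
 \E(h_jN_\theta h_j)\le\|h_j\|_{4/3}\|N_\theta h_j\|_4
 \le I_j^{3/4}(\kappa I_j/\theta)^{1/4}=(\kappa/\theta)^{1/4}I_j .
\]
Multiply by $pq\theta$ and sum over $j\in E'$. By \eqref{deriv}, \eqref{infl}
and \eqref{VKW},
\begin{equation}\label{far}
 \sum_{A\subseteq E'}|A|\,\theta^{|A|}\hat f(A)^2\le\kappa^{1/4}KV .
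\end{equation}

Recall that $K$ is the mean of $|A|$ under the weights $\hat f(A)^2/V$.
Jensen's inequality, \eqref{near} and \eqref{far} therefore give
\[
 \theta^KV\le\sum_{A\ne\emptyset}\theta^{|A|}\hat f(A)^2
 \le K\theta^{2K}V+K^{3/2}\theta^{-32K}\sqrt W .
\]
Since $K\ge1$ and $\theta\le1/8$, we have $2K\le\theta^{-K}$. So the first
term on the right is at most $\theta^KV/2$, and
\[
 \sqrt W\ge\tfrac12K^{-3/2}\theta^{33K}V\ge\theta^{35K}V .
\]
This is \eqref{main}.

Influences are constant on the orbits of the stabilizer of $e$, so
$I_j\le x'/\Delta$ for all $j$. Hence
$W\le pq\,(x')^2/\Delta=K^2V^2/(pq\Delta)$, and \eqref{main} gives
\begin{equation}\label{orbit}
 p\Delta\le K^2q^{-1}\theta^{-70K}\le\theta^{-72K}.
\end{equation}
Finally, $px'=KV/q$, and
\[
 q\log(1/\theta)\le\log(8/z)+2q\log(1/q)\le5\log(2/z).
\]
Taking logarithms in \eqref{main} and \eqref{orbit} gives the two bounds in
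\eqref{ode}. (They are trivial when their right-hand sides are negative.)
\end{proof}

\section{Concentration of the threshold}\label{Sconc}

\begin{proof}[Proof of Theorem \ref{Twindow}]
By duality assume $R\le1/2$. Let $L:=(\log D)/720$. For bounded $L$ the claims
follow from Lemma~\ref{Lbasic} by enlarging $C$, so assume $L\ge9$. If
$p\ge\mu/2$, then $p\Delta\ge D/4\ge\sqrt D$. Since $z\ge x$, the second bound
in \eqref{ode} gives
\begin{equation}\label{odeL}
 p\,x'\ge\frac{L\,x(1-x)}{\log(2/x)},\qquad \mu/2\le p<1 .
\end{equation}

For $p\ge\mu$ we have $x/\log(2/x)\ge1/3$, so
$-p\frac d{dp}\log(1-x)\ge L/3$. Integrating from $\mu$,
\begin{equation}\label{tailu}
 \Pr\bigl(T\ge(1+u)\mu\bigr)\le(1+u)^{-L/3},\qquad u>0 .
\end{equation}
For $\mu/2\le p\le\mu$ we have $1-x\ge1/2$, so
$-p\frac d{dp}\log^2(2/x)\ge L$. Integrating, we find that
$\log^2(2/x)\ge Lu$ at $p=(1-u)\mu$, for $0<u\le1/2$. Using monotonicity for
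$1/2<u\le1$, and $T>0$ for $u>1$, we obtain
\begin{equation}\label{taill}
 \Pr\bigl(T\le(1-u)\mu\bigr)\le2\exp\bigl(-\sqrt{Lu/2}\bigr),\qquad u>0 .
\end{equation}

Integrating these tails against $2u\,du$, and using $\mu\le2R$, gives
$\E(T-\mu)^2\le(C_1R/L)^2$ for an absolute constant $C_1$. This proves
\eqref{var}. Since $\E T=R$, it also shows that $|R-\mu|\le C_1R/L$.

If $\delta<2C_1/L$, then \eqref{upper} and \eqref{lower} are trivial for large
$C$. Otherwise $|R-\mu|\le\delta R/2$. Then $T\ge(1+\delta)R$ implies
$T\ge(1+\delta/4)\mu$, and $T\le(1-\delta)R$ implies $T\le(1-\delta/4)\mu$. So
\eqref{upper} and \eqref{lower} follow from \eqref{tailu} and \eqref{taill}
with $u=\delta/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tdouble}]
Here $D=\Rb(n-1)\ge\frac12\min(k,n-k)$, so sufficiency follows from
Theorem~\ref{Twindow}.

For necessity, the criterion in Lemma~\ref{Lbasic} is invariant under duality.
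We may thus pass to a subsequence on which $R\le1/2$ and $k$ is bounded. The
set $S_{3R/2}$ is empty with probability $(1-3R/2)^n\ge\exp(-3k)$, so
\eqref{cap} fails for $\delta=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcrit}]
If $T'$ is an independent copy of $T$, then
\[
 \int_0^1W\,dp\le\int_0^1x(1-x)\,dp=\tfrac12\E|T-T'|\le\E|T-R|.
\]
With Lemma~\ref{Lbasic}, this proves necessity.

Conversely, suppose $\int W=o(\Rb)$. Duality replaces $W(p)$ by $W(1-p)$, so
assume $R\le1/2$. Fix $0<\eta<1/2$, and let $J$ be the interval on which
$\eta\le x\le1-\eta$. On $J$ we have $V\ge\eta/2$, $z\ge\eta$ and, by Markov's
inequality, $p\le R/\eta$. Fix $0<\omega<\eta^2/4$. At the points of $J$ where
$W\le\omega$, the first bound in \eqref{ode} gives
\[
 x'\ge c_\eta R^{-1}\log\bigl(\eta^2/(4\omega)\bigr),
\]
with $c_\eta>0$ depending only on $\eta$. Since $\int x'=1$, these points have
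measure at most $R/\bigl(c_\eta\log(\eta^2/(4\omega))\bigr)$. The other points
have measure at most $\omega^{-1}\int W=o(R)$. As $\omega$ is arbitrary,
$|J|=o(R)$.

Now $\mu\in J$ and $\Pr(T\in J)=1-2\eta$, so $(T-\mu)/R\to0$ in probability.
The second moments are bounded, so $\E|T-\mu|=o(R)$. Hence
$\E|T-R|\le2\E|T-\mu|=o(R)$, and Lemma~\ref{Lbasic} applies.
\end{proof}

\section{Block decoding of BCH codes}\label{SBCH}

Let $n=2^m$ and $2\le2t\le n-2$. The extended primitive narrow-sense BCH code
with parameter $t$ consists of the binary words $(w_\xi)_{\xi\in\F_n}$ such
that $\sum_\xi w_\xi\xi^i=0$ for $0\le i\le2t$, where $0^0=1$. Write $r:=n-k$
for its redundancy and $d$ for its minimum distance. We use the following
classical facts; see \cite[Chapters 7--9]{MS}.
\begin{enumerate}
\item[(a)] The code is invariant under the affine group of $\F_n$, and so is
doubly transitive.
\item[(b)] $r\le mt+1$ and $2t+2\le d\le r+1$. In particular $d\ge r/m$.
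\item[(c)] $k$ is the number of residues $i$ modulo $n-1$ such that none of
$i,2i,4i,\dots$ is congruent to one of $1,\dots,2t$.
\item[(d)] Every dual codeword has the form $\xi\mapsto b+\Tr g(\xi)$, where
$b\in\F_2$ and $g$ is zero or a polynomial of odd degree less than $2t$. If
$g\ne0$, the Weil--Carlitz--Uchiyama bound gives
$|\sum_\xi(-1)^{\Tr g(\xi)}|\le2t\sqrt n$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{TBCH}]
Let $p=R+\delta\Rb$. If the codeword is not determined, then some nonzero
codeword vanishes on $S$, so at least $d$ positions lie outside $\cl(S)$. By
Markov's inequality, the failure probability $P$ satisfies
\begin{equation}\label{block}
 P\le nq(1-x)/d .
\end{equation}
Passing to subsequences, it suffices to treat four cases.

\emph{Case 1: $R\le1/2$ and $2t\ge n/4$.} By (b), \eqref{block} and
\eqref{upper}, we have $P\le4(1-x)\le Ck^{-c\delta}\to0$.

\emph{Case 2: $R\le1/2$ and $2t<n/4$.} Write residues as nonzero $m$-bit
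strings, so that doubling is a cyclic shift. The strings of $1,\dots,2t$ all
begin with two zeros. Every string with no two cyclically adjacent zeros is
therefore counted in (c), and $k\ge2^{\lfloor m/2\rfloor}$. Also
$d\ge r/m\ge n/(2m)$. Thus $P\le Cm\,k^{-c\delta}\to0$.

\emph{Case 3: $R>1/2$ and $r\ge n^{1/5}$.} Now $nq\le r$, so
Theorem~\ref{Twindow} gives
\[
 P\le m(1-x)\le Cm\exp\bigl(-c\sqrt{\delta m}\bigr)\to0 .
\]

\emph{Case 4: $R>1/2$ and $r<n^{1/5}$.} Here the usual argument from small
bias suffices. Let $v_\xi\in\F_2^r$ be the columns of a parity-check matrix of
rank $r$. Decoding succeeds if the erased columns are independent. By (b),
$2t\le r$. So by (d), every nonzero linear functional $\lambda$ on $\F_2^r$
satisfies
\[
 \frac1n\sum_\xi(-1)^{\lambda(v_\xi)}\le n^{-3/10}.
\]
(For the all-ones dual word the left side is $-1$.) Averaging over the
functionals that vanish on a subspace of dimension $i$ shows that this
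subspace contains at most a fraction $2^{i-r}+n^{-3/10}$ of the columns.

The number of erasures is binomial with mean $(1-\delta)r\to\infty$, and so is
at most $(1-\delta/2)r$ with probability $1-o(1)$. Condition on such a number
and draw the erased positions one at a time. At least $n/2$ positions remain
at each draw, so each column lies in the span of its predecessors with
probability at most $2(2^{-\delta r/2}+n^{-3/10})$. Hence
$P\le o(1)+2r(2^{-\delta r/2}+n^{-3/10})\to0$.
\end{proof}

\section{Examples}\label{Sex}

\begin{example}[Finite geometries and polynomials]\label{Egeom}
Theorem~\ref{Tdouble} answers both questions about the projective plane in
Section~\ref{Sintro} in the affirmative. The dual code there is one of the
finite-geometry low-density parity-check codes of \cite{KLF}. The theorem
applies equally to the code spanned by the flats of a given dimension in a
finite affine or projective space, and to every affine-invariant code,
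provided that the dimension and the redundancy grow. The latter class includes
the duals of extended BCH codes, lifted Reed--Solomon codes, and generalized
Reed--Muller codes of any degree over any finite field.

For binary Reed--Muller codes more is known in particular ranges. The papers
\cite{ASW,SS,BHSS} obtain block decoding, while our conclusion concerns symbol
decoding. At constant rate, the recent preprint \cite{RMscale} uses the
recursive structure of these codes to prove $\Var T\le n^{-1+o(1)}$.
\end{example}

\begin{example}[Direct sums]\label{Eblocks}
Let $M$ be a direct sum of at least two copies of the uniform matroid of rank
$a$ on $b\ge2a$ elements. It is transitive, and over a large field it is the
matroid of a direct sum of Reed--Solomon codes. Here $R=a/b$ and
$\Delta=b-1$, so $a/2\le D<a$. The threshold $T$ is the $a$th smallest of
$b-1$ uniform variables, whence
\[
 \frac{\Var T}{R^2}=\frac{b-a}{a(b+1)}\ge\frac1{3a}.
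\]
By the tail bound in Lemma~\ref{Lbasic}, $(T/R)^2$ is uniformly integrable.
So for any fixed $a$, however large, these matroids fail to achieve capacity,
whatever $b$ and the number of copies may be. The hypothesis $D\to\infty$ thus
cannot be replaced by $D\ge D_0$ for any constant $D_0$.

The example shows that the worst case of $\Var T/\Rb^2$ lies between the
orders $1/D$ and $1/\log^2D$. We do not know the true order, even for doubly
transitive codes.
\end{example}

\begin{example}[Spanning trees and spanning acycles]\label{Eacycle}
For the cycle matroid of the complete graph on $N$ vertices, $R=2/N$ and,
when $N\ge7$, $\Delta=2(N-2)$. So $D\to4$. Frieze \cite{Frieze} showed that
$\E c^*\to\zeta(3)$, while $k^2/(2n)\to1$. Hence
$\Var T/R^2\to\zeta(3)-1>0$, and the threshold is coarse.

In higher dimensions this excess disappears. Consider the simplicial matroid,
over any field, whose elements are the $s$-subsets of an $N$-set, with
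$4\le s<N/2$. Here $n=\binom Ns$, $k=\binom{N-1}{s-1}$ and $R=s/N$. Under the
symmetric group, the orbits of a point stabilizer on the other elements have
sizes $\binom si\binom{N-s}i\ge N-s$ for $1\le i\le s$. Thus $D\ge s/2$.
Corollary~\ref{Ccost} shows that the minimum spanning acycle has expected cost
\[
 \frac s{2N}\binom{N-1}{s-1}\Bigl(1+O\bigl(1/\log^2s\bigr)\Bigr),
\]
uniformly in $N$ and in the field.
\end{example}

\end{document}
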